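\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sc}{\mathbb{S}^1}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CD}{C^{2+\mathrm{Dini}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{step}{Step}
\newtheorem{case}{Case}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
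\newtheorem{ex}[thm]{Example}

\title[Exceptional minimal sets are piecewise linear]{Exceptional minimal sets of smooth codimension-one foliations are piecewise linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dippolito's conjecture, in its piecewise linear form, for transversely oriented codimension-one foliations of closed manifolds and for finitely generated groups of circle diffeomorphisms, as soon as second derivatives are Dini continuous. This covers the classes $C^{2+\alpha}$ and $C^\infty$. The conjecture was known for groups of real-analytic diffeomorphisms. In the same regularity, we show that exceptional minimal sets have zero Lebesgue measure and finitely many boundary leaves, and that minimal foliations and actions are ergodic.

\smallskip
{\noindent\footnotesize \textbf{MSC\textup{2020}:} Primary 37C85, 57R30. Secondary 37E10, 37A40.}
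\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{On Dippolito's conjecture}
A minimal set of a codimension-one foliation is \emph{exceptional} when it is transversely a Cantor set. For a group acting on the circle, the corresponding object is a minimal invariant Cantor set. The familiar examples, such as limit sets of Fuchsian groups of the second kind, are governed by a finite amount of combinatorial data. Several old problems ask whether this is always so in class $C^2$.

One of them is due to Dippolito \cite{Dip}. He predicted that an exceptional minimal set carries a transverse measure which holonomy maps multiply by locally constant factors. Such a measure provides a coordinate in which the holonomy is piecewise linear. For groups, the problem is recorded in this form in \cite[Question 16]{NavICM}.

\begin{conj}[Dippolito]\label{conj}
If a finitely generated group of $C^2$ circle diffeomorphisms has a minimal invariant Cantor set, then its action on this set is topologically conjugate to that of a group of piecewise linear homeomorphisms.
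\end{conj}

The closest earlier result is by Alvarez, Barrientos, Filimonov, Kleptsyn, Malicet, Meni\~no and Triestino \cite{ABF}: if the group consists of \emph{real-analytic} diffeomorphisms, then it is semi-conjugate to a subgroup of Thompson's group $T$. Their proof uses that such a group is virtually free, together with the partition of Deroin, Kleptsyn and Navas \cite{DKN18}. Virtual freeness fails in class $C^\infty$, where $T$ itself acts with a minimal Cantor set \cite{GS}. Foliations are not covered by \cite{ABF}, even analytic ones.

Here we dispense with both analyticity and the group structure. A diffeomorphism is of class $\CD$ if, on compact sets, its second derivative has a modulus of continuity $\omega$ with $\int_0^1\omega(t)\,dt/t<\infty$. This class is stable under composition and inversion, and contains $C^{2+\alpha}$ for all $\alpha>0$. All our diffeomorphisms preserve orientation. By a \emph{$\CD$ foliation} we mean a transversely oriented, codimension-one $C^2$ foliation of a closed connected manifold whose transverse changes of coordinates are $\CD$.

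\begin{thmA}\label{t:group}
Let $G$ be a finitely generated group of $\CD$ circle diffeomorphisms with a minimal invariant Cantor set $\Lambda$. There are a homomorphism $\rho:G\to T$ and a homeomorphism $h$ of $\Sc$ such that
\[h(g(x))=\rho(g)(h(x))\quad\text{for all }g\in G\text{ and }x\in\Lambda.\]
Moreover, the minimal action obtained by collapsing the gaps of $\Lambda$ is conjugate to an action by elements of $T$.
\end{thmA}

\begin{thmA}\label{t:fol}
Let $\cM$ be an exceptional minimal set of a $\CD$ foliation. There are a complete transversal $X$ and a non-atomic probability measure $\mu$ with support $X\cap\cM$ with the following property. For every holonomy map between intervals of $X$, the Radon--Nikodym derivative with respect to $\mu$ takes values in $2^{\Z}$ and is locally constant outside a locally finite set.
\end{thmA}

\begin{rem}
Break points have to be allowed, as they are in Conjecture \ref{conj} and in \cite{ABF}. Consider a Fuchsian group with a cusp and a funnel. A parabolic element attracts the limit set on one side of its fixed point and repels it on the other. If it multiplied a finite measure of full support by a constant near this point, the constant would be both smaller and larger than $1$.
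\end{rem}

\subsection{Finiteness and Lebesgue measure}
Ghys and Sullivan asked whether exceptional minimal sets have zero measure, and Hector asked whether their gaps form finitely many orbits \cite[Questions 14 and 15]{NavICM}. Positive answers are known under dynamical assumptions: for Markov minimal sets \cite{CC88}, and for groups with the property $(\Lambda\star)$ of \cite{DKN09}, which Czudek \cite{Czu} recently verified for the $C^2$ actions of $T$. Without such assumptions, both questions were settled for groups of real-analytic diffeomorphisms in \cite{DKN18}. For foliations, \cite{NavICM} lists them as open even in the analytic case.

\begin{thmA}\label{t:finite}
Let $\cM$ be an exceptional minimal set of a $\CD$ foliation of $M$.
\begin{enumerate}[\rm (1)]
\item The set $\cM$ has zero Lebesgue measure.
\item Only finitely many leaves of $\cM$ are semi-exceptional, that is, border $M\setminus\cM$. In particular $M\setminus\cM$ has finitely many components.
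\item For each semi-exceptional leaf, the holonomy germs restricted to $\cM$ form an infinite cyclic group.
\end{enumerate}
Likewise, in Theorem \ref{t:group} the set $\Lambda$ has zero measure and finitely many orbits of gaps.
\end{thmA}

For germs restricted to $\cM$, item (3) answers a second conjecture of Dippolito (see \cite[Conjecture 1.2]{ABF}). That conjecture was regarded as a prerequisite for the first one. In our approach it is a consequence.

\subsection{On the ergodicity of minimal foliations}
Ghys and Sullivan also asked whether minimality implies ergodicity \cite[Question 17]{NavICM}. This is known for groups with the property $(\star)$ of \cite{DKN09}, and for several algebraic classes of analytic groups \cite{FK,DKN18,AFK}. Our basic estimate gives a short proof with no such restriction.

\begin{thmA}\label{t:ergodic}
If all leaves of a $\CD$ foliation are dense, then every measurable union of leaves has zero or full Lebesgue measure. In particular, a finitely generated group of $\CD$ circle diffeomorphisms which acts minimally is ergodic.
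\end{thmA}

\begin{rem}
We do not settle any of these questions in class $C^2$, where they were posed. The Dini condition enters only through Lemma \ref{l:kernel}. In particular, Theorems \ref{t:group}--\ref{t:finite} hold in class $C^2$ whenever the conclusion of Proposition \ref{p:gap} does.
\end{rem}

\subsection{Organization of the paper}
Section \ref{s:words} contains the basic estimate. Take a shortest word that sends some point of a given interval into a fixed finite set. The successive images of the interval may overlap heavily, but certain associated \emph{rectangles} are disjoint, and this bounds the distortion of cross-ratios. The analytic input is classical. The Liouville cocycle was applied to circle actions by Navas \cite{Nav02}, and bounds for cross-ratio distortion by the product of the two lateral lengths appear in Kozlovski's work \cite{Koz}; see also \cite[Chapter IV]{dMvS}. Obtaining disjointness from an extremal choice of word is in the spirit of \cite{FK,DKN18}. What we add is the disjointness of the rectangles.

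In Section \ref{s:gaps} we deduce that every interval contains a large gap near one of its ends, and we attach neighbourhoods to the gaps in an almost equivariant way. In Section \ref{s:tree} we count these neighbourhoods to build a nested family of partitions, which takes the place of the ping-pong partitions of \cite{ABF}. Theorems \ref{t:group}--\ref{t:finite} are proved in Section \ref{s:real}. Theorem \ref{t:ergodic} is proved in Section \ref{s:erg}, which depends on Section \ref{s:words} only.

\section{Shortest words and the Liouville measure}\label{s:words}

\subsection{Generating systems}

\begin{dfn}
A \emph{generating system} is a finite set $S$, closed under inversion, of increasing $\CD$ diffeomorphisms $s:D_s\to D_{s^{-1}}$ between compact intervals of $\R$. For a word $g=s_n\cdots s_1$ we write $g_j=s_j\cdots s_1$ and $g_0=\mathrm{id}$. The word is \emph{defined} at $x$ if $g_j(x)\in D_{s_{j+1}}$ for all $j<n$.

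A Cantor set $\Lambda\subset\R$ is \emph{exceptional} for $S$ if
\begin{itemize}
\item each $D_s$ meets $\Lambda$ and has its endpoints outside $\Lambda$,
\item $s(\Lambda\cap D_s)=\Lambda\cap D_{s^{-1}}$ for every $s\in S$, and
\item the orbit of every point of $\Lambda$ is dense in $\Lambda$.
\end{itemize}
\end{dfn}

\begin{ex}[Groups]\label{e:group}
In the setting of Theorem \ref{t:group}, cut $\Sc=\R/\Z$ at a point $0\notin\Lambda$. For each generator $g$ of $G$ and each component of $(0,1)\setminus\{g^{-1}(0)\}$ that meets $\Lambda$, restrict $g$ to a compact subinterval whose interior contains the part of $\Lambda$ in that component. These \emph{branches} and their inverses form a generating system for which $\Lambda$ is exceptional.
\end{ex}

\begin{ex}[Foliations]\label{e:fol}
Let $X$ be a finite union of open transverse arcs with disjoint closures which meets every leaf. We view $X$ as a bounded open subset of $\R$. For any compact $K\subset X$ there is a generating system of holonomy maps of $X$ such that every holonomy germ between two points of $K$ is the germ of a word. This is the compact generation of the holonomy pseudogroup \cite{Hae}: one covers leafwise paths by chains of plaques from a finite atlas. The domains can be enlarged slightly, so their endpoints may be taken in any prescribed dense union of leaves.

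Given an exceptional minimal set $\cM$, we take the endpoints of the arcs and of the domains outside $\cM$, and set $K=\Lambda=X\cap\cM$. After discarding the maps whose domain misses $\Lambda$, the set $\Lambda$ is exceptional for the system.
\end{ex}

\subsection{The basic estimate}
The \emph{Liouville measure} on the half-plane $\{u<v\}$ is $d\lambda=du\,dv/(v-u)^2$. We let increasing maps act diagonally on the half-plane. If $A\subset D_s^2$ has finite Liouville measure, then
\begin{equation}\label{eq:cocycle}
\lambda(sA)-\lambda(A)=\iint_A k_s\,du\,dv,\qquad k_s(u,v)=\frac{s'(u)s'(v)}{(s(v)-s(u))^2}-\frac1{(v-u)^2}.
\end{equation}

\begin{lem}\label{l:kernel}
For every generating system $S$, the number $\kappa=\sum_{s\in S}\iint_{D_s^2}|k_s|\,du\,dv$ is finite.
\end{lem}

\begin{proof}
Put $t=v-u>0$ and $q=(s(v)-s(u))/t$, so that $k_s=(s'(u)s'(v)-q^2)/(qt)^2$. If $\omega$ is the modulus of continuity of $s''$, then
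\[s'(v)=s'(u)+s''(u)t+O(t\omega(t)),\qquad q=s'(u)+\tfrac12s''(u)t+O(t\omega(t)).\]
Hence $s'(u)s'(v)-q^2=O(t\omega(t)+t^2)$. As $q$ is bounded below, $k_s=O(1+\omega(t)/t)$, which is integrable.
\end{proof}

\begin{prop}\label{p:basic}
Let $S$ be a generating system, and let $F$ be a finite set containing the endpoints of all the $D_s$. Let $I=(a,b)$ be a bounded interval, and suppose that some word sends some point of $I$ into $F$. Then there are a point $y\in I$ and a word $g$, defined on $[a,b]$, such that $g(y)\in F$ and
\[|\lambda(gA)-\lambda(A)|\le\kappa\]
for every Borel set $A\subset(a,y)\times(y,b)$ of finite Liouville measure.
\end{prop}

\begin{proof}
Among all pairs $(y,g)$ with $y\in I$, $g$ defined at $y$ and $g(y)\in F$, take one for which the length $n$ of $g=s_n\cdots s_1$ is least. Put $y_j=g_j(y)$.

Suppose that $j<n$ and that $g_j$ is defined on $[a,b]$. By minimality, the open interval $g_j(I)$ misses $F$. It meets $D_{s_{j+1}}$ at $y_j$, so its closure lies in $D_{s_{j+1}}$. By induction, $g$ is defined on $[a,b]$. We write $g_j(I)=(a_j,b_j)$.

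Next, we have
\begin{equation}\label{eq:short}
y_k\notin(a_j,b_j)\quad\text{whenever }j<k\le n.
\end{equation}
Otherwise the shorter word $s_n\cdots s_{k+1}g_j$ would send the point $g_j^{-1}(y_k)\in I$ into $F$.

It follows that the rectangles $\Pi_j=(a_j,y_j)\times(y_j,b_j)$ are pairwise disjoint. Indeed, if $(u,v)\in\Pi_j\cap\Pi_k$ with $j<k$, then $a_j<u<y_k<v<b_j$, contrary to \eqref{eq:short}. Since $g_jA\subset\Pi_j$, formula \eqref{eq:cocycle} gives
\[|\lambda(gA)-\lambda(A)|\le\sum_{s\in S}\ \sum_{j:\,s_{j+1}=s}\ \iint_{\Pi_j}|k_s|\,du\,dv\le\kappa.\qedhere\]
\end{proof}

\section{Gaps and their neighbourhoods}\label{s:gaps}

Throughout Sections \ref{s:gaps}--\ref{s:real}, the Cantor set $\Lambda$ is exceptional for a generating system $S$, and $H=(\min\Lambda,\max\Lambda)$. A \emph{gap} is the \emph{closure} of a bounded component of $\R\setminus\Lambda$. Distinct gaps are disjoint, and a word defined on a gap maps it onto a gap.

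Let $F$ consist of the endpoints of the $D_s$ and of one interior point of some gap. Let $\cJ_0$ be the finite, non-empty set of gaps that meet $F$. Let $\cJ$ be the set of gaps $J$ such that some word defined on $J$ maps it to an element of $\cJ_0$. If $J\in\cJ$ and $J\subset D_s$, then $sJ\in\cJ$.

\subsection{Large gaps}

\begin{prop}\label{p:gap}
There is $R\ge1$ with the following property. If $a<b$ are points of $\Lambda$ and $(a,b)$ meets $\Lambda$, then $[a,b]$ contains a gap $J\in\cJ$ with $\dist(J,\{a,b\})\le R|J|$.
\end{prop}

\begin{proof}
Let $x$ be an endpoint of a gap of $\cJ_0$. Its orbit contains a point $x'\in(a,b)$. Like $x$, this point is isolated on one side in $\Lambda$, so it is an endpoint of a gap contained in $[a,b]$. Move this gap along a word that sends $x'$ to $x$. At each stage the current gap either meets $F$ or lies in the domain of the next letter. It therefore reaches $\cJ_0$, at the latest at the end of the word. So Proposition \ref{p:basic} applies to $(a,b)$.

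Let $y$ and $g$ be given by that proposition. As $F$ misses $\Lambda$, the point $y$ is interior to a gap $J=[c,d]\subset[a,b]$, and $gJ\in\cJ_0$. For $A=(a,c)\times(d,b)$ one has
\[e^{\lambda(A)}=\frac{(d-a)(b-c)}{(d-c)(b-a)},\quad\text{whence}\quad\frac{\min\{d-a,\,b-c\}}{2|J|}\le e^{\lambda(A)}\le\frac{|H|}{|J|}.\]
In the same way $e^{\lambda(gA)}\le|H|/|gJ|$. Since $\lambda(A)\le\lambda(gA)+\kappa$, we may take
\[R=2e^\kappa|H|\big/\min_{J'\in\cJ_0}|J'|.\qedhere\]
\end{proof}

\subsection{Almost equivariant neighbourhoods}
For a gap $J$, put $J[r]=\{x:\dist(x,J)\le r|J|\}$. A word $g=s_n\cdots s_1$ is \emph{$\delta$-simple} at $J$ if it is defined on $J$ and the gaps $g_0J,\dots,g_{n-1}J$ are distinct and have length at most $\delta$. Nothing is required of the last gap $g_nJ$. The next lemma is the standard argument of Schwartz and Sacksteder \cite{Sac}.

\begin{lem}\label{l:schwartz}
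Let $0<\theta\le\log2$. If $\delta$ is small enough, every word $g$ which is $\delta$-simple at a gap $J$ is defined on $J[20R]$, and
\[e^{-\theta}\le g'(x)\,\frac{|J|}{|gJ|}\le e^\theta\quad\text{for all }x\in J[20R].\]
\end{lem}

\begin{proof}
Let $C$ bound $|s''/s'|$ for all $s\in S$. Let $\sigma(\delta)$ be the total length of the gaps of length at most $\delta$; it tends to $0$ with $\delta$. Assume that $82R\delta<\dist(F,\Lambda)$ and $82RC\sigma(\delta)\le\theta$.

If the conclusion holds for $g_0,\dots,g_j$ with $j<n$, then $|g_i(J[20R])|\le82R|g_iJ|$ for $i\le j$. Hence $g_j(J[20R])$ misses $F$ and lies in $D_{s_{j+1}}$. The oscillation of $\log g_{j+1}'$ on $J[20R]$ is at most $82RC\sum_{i\le j}|g_iJ|\le\theta$. The mean value theorem on $J$ gives the conclusion for $g_{j+1}$.
\end{proof}

A \emph{block} is an interval $(\min K,\max K)$, where $K$ is a non-empty, open and closed subset of $\Lambda$. Each endpoint of a block belongs to a gap or is an endpoint of $H$. A gap that meets a block is contained in it. We denote by $O_s$ the block defined by $\Lambda\cap D_s$, so that $s(O_s)=O_{s^{-1}}$.

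\begin{prop}\label{p:V}
There are blocks $V_J\supset J$, indexed by $J\in\cJ$, with the following properties.
\begin{enumerate}[\rm (V1)]
\item $\sum_{J\in\cJ}|V_J|<\infty$.
\item For every $s\in S$, all but finitely many of the $J\in\cJ$ for which $V_J$ meets $O_s$ satisfy $V_J\subset O_s$ and $s(V_J)=V_{sJ}$.
\item If $a<b$ are points of $\Lambda$ and $(a,b)$ meets $\Lambda$, then $[a,b]$ contains a gap $J\in\cJ$ such that $\overline{V_J}$ contains $a$ or $b$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose neighbourhoods whose endpoints are far from $\Lambda$, and then transport them.

\begin{step}
There is $\beta\in(0,1/2]$ such that every $J\in\cJ$ admits a compact interval $U$ with $J[2R]\subset U\subset J[10R]$ and $\dist(\partial U,\Lambda)\ge\beta|J|$.
\end{step}

Take $\delta_0$ as in Lemma \ref{l:schwartz} for $\theta=\log2$, and smaller than the length of every gap of $\cJ_0$. For each of the finitely many gaps $J'$ with $|J'|>\delta_0$, choose a compact interval $U'$ with $J'[4R]\subset U'\subset J'[5R]$ and with endpoints outside $\Lambda$. Fix $\beta\le1/2$ so that $\dist(\partial U',\Lambda)\ge2\beta|J'|$ in all these cases.

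Given $J\in\cJ$, let $g$ be a shortest word that maps $J$ to such a gap $J'$. It is $\delta_0$-simple at $J$. So $g^{-1}$ is defined on $J'[10R]$, where its derivative is within a factor $2$ of $|J|/|J'|$. The interval $U=g^{-1}(U')$ has the required properties.

\begin{step}
Construction of the blocks.
\end{step}

Choose $\theta\le\log2$ with $20R(e^\theta-1)<\beta/2$, and a corresponding $\delta$ from Lemma \ref{l:schwartz}. Let $\Gamma$ be the graph whose vertices are the gaps of $\cJ$ of length at most $\delta$, with an edge labelled $s$ from $J$ to $sJ$ whenever both are vertices. We read paths as words. In each component of $\Gamma$, pick a vertex $J_*$ and an interval $U$ for $J_*$ as in Step 1. Put $K=\Lambda\cap U$.

If $\phi$ is a self-avoiding path from $J_*$ to $J$, then Lemma \ref{l:schwartz} gives
\begin{equation}\label{eq:U}
J[R]\subset\phi(U)\subset J[20R],\qquad\dist(\partial\phi(U),\Lambda)\ge\beta|J|/2.
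\end{equation}
Let $\gamma$ be a closed path at $J$ with no repeated vertex other than its two ends. It fixes the endpoints of $J$, and $|\gamma'-1|\le e^\theta-1$ on $J[20R]$. So it moves the endpoints of $\phi(U)$ by less than $\beta|J|/2$. By \eqref{eq:U}, the intervals $\gamma\phi(U)$ and $\phi(U)$ contain the same points of $\Lambda$, that is,
\begin{equation}\label{eq:loop}
\gamma\phi(K)=\phi(K).
\end{equation}

We claim that every path $g$ from $J_*$ is defined on $K$, and that $g(K)=\psi(K)$ for some self-avoiding path $\psi$ with the same ends as $g$. Suppose this holds for $g$, and append an edge $s$. The word $s\psi$ is $\delta$-simple at $J_*$, hence defined on $K$. Either it is self-avoiding, or it has the form $\gamma\phi$ as above, and then \eqref{eq:loop} lets us replace it by $\phi$. The claim follows by induction.

In particular, closed paths at $J_*$ map $K$ onto itself. So the set $K_J=g(K)$ does not depend on the path $g$ from $J_*$ to $J$, and $s(K_J)=K_{sJ}$ for every edge of $\Gamma$. Let $V_J$ be the block defined by $K_J$. For the finitely many $J\in\cJ$ with $|J|>\delta$, set $V_J=H$.

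By \eqref{eq:U}, the closure of $V_J$ contains $\Lambda\cap J[R]$. This gives $J\subset V_J$, and (V3) follows from Proposition \ref{p:gap}. For vertices of $\Gamma$ we have $|V_J|\le41R|J|$, which gives (V1). Finally, if $J$ is small enough and $V_J$ meets $O_s$, then $V_J\subset O_s$ and both $J$ and $sJ$ are vertices of $\Gamma$. This gives (V2).
\end{proof}

\section{Binary partitions}\label{s:tree}

\begin{dfn}[Binary partition]\label{d:binary}
A \emph{binary partition} of $\Lambda$ is a family of non-empty open intervals $I_w$ and sets $c_w$, indexed by the finite sequences $w$ of $0$'s and $1$'s, such that:
\begin{itemize}
\item $I_\varnothing=H$, and $I_w$ is the disjoint union of $I_{w0}$, $c_w$ and $I_{w1}$, in this order;
\item each $c_w$ is a gap or a point of $\Lambda$, and every gap is some $c_w$.
\end{itemize}
The length $|w|$ is the \emph{depth} of $I_w$ and of $c_w$. A word $g$ is a \emph{prefix replacement} on $I_w$ if it is defined on $\overline{I_w}$ and there is $w'$ such that $g(c_{wu})=c_{w'u}$ for all $u$. In that case $g(I_{wu})=I_{w'u}$, because the union of the gaps is dense in $H$.

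The partition is \emph{invariant} if there is $n$ such that, for every $s\in S$ and every $w$ with $|w|\ge n$, either $I_w$ is disjoint from $O_s$ or $s$ is a prefix replacement on $I_w$.
\end{dfn}

The aim of this section is the following structure theorem.

\begin{thm}\label{t:partition}
The set $\Lambda$ admits an invariant binary partition, and it has zero Lebesgue measure.
\end{thm}

\subsection{The counting function}
For $x\in H$ put
\[N(x)=\#\{J\in\cJ:x\in V_J\}\in\{0,1,\dots,\infty\}.\]
The sets $\{N\ge k\}$ are open. The function $N$ is constant on each gap, and finite there by (V1).

A \emph{cut} is either a gap, or a point of $H$ which lies in no gap and at which $N$ is finite. A \emph{cell} is a component of $\{N\ge k\}$ for some integer $k\ge0$. A cell has its endpoints in $\Lambda$ and contains every gap that it meets. A point $x$ with $N(x)<\infty$ lies in at most $N(x)+1$ cells.

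For a cell $W$, let $\ell(W)=\min_WN$, and let $E(W)$ be the ordered set of cuts in $W$ on which $N=\ell(W)$. Then $W$ is a component of $\{N\ge\ell(W)\}$, and the components of $W\setminus\bigcup E(W)$ are again cells. Each cut $c$ belongs to $E(W)$ for exactly one cell $W=W(c)$, namely the component of $\{N\ge N(c)\}$ containing $c$.

\begin{lem}\label{l:discrete}
A compact subset of a cell $W$ meets only finitely many members of $E(W)$.
\end{lem}

\begin{proof}
Otherwise there is a monotone sequence of distinct cuts $c_i\in E(W)$ converging to a point $x\in W\cap\Lambda$. By symmetry we may assume that it is decreasing. Put $\ell=\ell(W)$, and let $\cB$ be the set of $J\in\cJ$ such that $V_J$ contains $(x,x+\eps)$ for some $\eps>0$.

We have $\#\cB\ge N(x)\ge\ell$. Each $V_J$ with $J\in\cB$ contains $c_i$ for all large $i$, and $N(c_i)=\ell$. So $\#\cB=\ell$, and for large $i$ the inclusion $c_i\subset V_J$ holds only when $J\in\cB$. Put $b=\max c_i$, with $i$ so large that, in addition, $[x,b]$ contains no gap of $\cB$.

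By (V3) there is a gap $J\in\cJ$ in $[x,b]$ such that $\overline{V_J}$ contains $x$ or $b$. If it contains $x$, then $J\in\cB$. Suppose it contains $b$. The set $\Lambda$ accumulates at $b$ from the right, so $b$ is not the right endpoint of a block. Hence $c_i\subset V_J$, and again $J\in\cB$. Both cases contradict the choice of $i$.
\end{proof}

Thus $E(W)$ is ordered like an interval of $\Z$, and it can accumulate only at the endpoints of $W$. We single out one of its members, the \emph{origin} $o(W)$. If $E(W)$ has a first member, we take that one. If it has no first member but has a last one, we take the last.

In the remaining case, $E(W)$ accumulates at both endpoints of $W$. Consider then
\[\cA(W)=\{J\in\cJ: J\subset W\text{ and }\overline{V_J}\text{ contains an endpoint of }W\}.\]
This set is non-empty by (V3). Finitely many of these blocks $V_J$ that reach the same endpoint always contain a common member of $E(W)$, so $\#\cA(W)\le2\ell(W)$. We let $o(W)$ be the last member of $E(W)$ that lies strictly to the left of all the gaps of $\cA(W)$.

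\subsection{Construction of the partition}
Let $c$ be a cut and $W=W(c)$. Denote by $c^-$ and $c^+$ the predecessor and the successor of $c$ in $E(W)$, when they exist. Define
\[I(c)=\begin{cases}
W&\text{if }c=o(W),\\
(\max c^-,\ \sup W)&\text{if }c>o(W),\\
(\inf W,\ \min c^+)&\text{if }c<o(W).
\end{cases}\]
Each of the two components of $I(c)\setminus c$ has the form $I(c')$. Consider the right one. If $c\ge o(W)$ and $c^+$ exists, it is $I(c^+)$. In all other cases it is a component $W'$ of $W\setminus\bigcup E(W)$, hence equal to $I(o(W'))$. The left component is treated symmetrically. We call the two cuts $c'$ obtained in this way the \emph{children} of $c$.

Put $c_\varnothing=o(H)$, let $c_{w0}$ and $c_{w1}$ be the left and right children of $c_w$, and set $I_w=I(c_w)$.

\begin{lem}\label{l:all}
Every cut equals $c_w$ for exactly one $w$. In particular, $(I_w,c_w)_w$ is a binary partition.
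\end{lem}

\begin{proof}
Uniqueness follows from the decompositions $I_w=I_{w0}\sqcup c_w\sqcup I_{w1}$. A cut $c$ lies in finitely many cells
\[H=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_k=W(c),\]
where $W_{i+1}$ is a component of $W_i\setminus\bigcup E(W_i)$. By Lemma \ref{l:discrete}, each member of $E(W_i)$, and also the origin of $W_{i+1}$, is reached from $o(W_i)$ by passing finitely many times to a child. So $c$ is reached from $o(H)$.
\end{proof}

\subsection{Invariance}

\begin{lem}\label{l:inv}
Let $s\in S$. Then $s$ maps cuts in $O_s$ to cuts, and all but finitely many cuts $c\subset O_s$ satisfy
\begin{equation}\label{eq:good}
I(c)\subset O_s\quad\text{and}\quad s(I(c))=I(sc).
\end{equation}
\end{lem}

\begin{proof}
Call $J\in\cJ$ \emph{regular} for $s$ if $V_J\subset O_s$ and $s(V_J)=V_{sJ}$. Call it \emph{singular} for $s$ if it is not regular and $V_J$ meets $O_s$. The map $J\mapsto sJ$ is a bijection from the regular gaps for $s$ to those for $s^{-1}$. By (V2), there are finitely many singular gaps.

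Let $\cB_s$ be the finite set of gaps in $O_s$ which are singular for $s$, or contain an endpoint of $V_J$ for some singular $J$. Remove from $O_s$ the gaps of $\cB_s$ and of $s^{-1}(\cB_{s^{-1}})$. What remains is a finite union of disjoint blocks. It is enough to consider the cuts in one of them, say $Q$.

The singular gaps contribute a constant to $N$ on $Q$, and likewise on $sQ$. The contributions of the regular gaps correspond under $s$. So there is an integer $m$ with
\[N(s(x))=N(x)+m\quad\text{for all }x\in Q.\]
Hence $s$ maps the cuts in $Q$ onto the cuts in $sQ$. Moreover, for a cut $c\subset Q$, the cells $W=W(c)$ and $W'=W(sc)$ satisfy
\begin{equation}\label{eq:cells}
s(W\cap Q)=W'\cap sQ,\qquad s\{e\in E(W):e\subset Q\}=\{e\in E(W'):e\subset sQ\}.
\end{equation}

\begin{case}
$W\subset Q$ and $W'\subset sQ$.
\end{case}

Here $sW=W'$ and $sE(W)=E(W')$. The gaps of $\cJ$ in $W$ are regular for $s$, and those in $W'$ are regular for $s^{-1}$. So $s\cA(W)=\cA(W')$ whenever these sets are needed to define the origins. It follows that $s(o(W))=o(W')$, and \eqref{eq:good} holds.

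\begin{case}
$W$ contains an endpoint of $Q$, or $W'$ contains an endpoint of $sQ$.
\end{case}

An endpoint of a block lies in finitely many cells, and by \eqref{eq:cells} each of $W$ and $W'$ determines the other. So only finitely many pairs $(W,W')$ occur in this case.

Suppose that for one such pair, infinitely many cuts of $E(W)$ in $Q$ violate \eqref{eq:good}. Extract a strictly monotone sequence $c_1,c_2,\dots$ of them, say an increasing one. By Lemma \ref{l:discrete}, we have $c_i\to\sup W$ and $sc_i\to\sup W'$. Hence $\sup W\in\overline Q$ and $s(\sup W)=\sup W'$. For large $i$ we have $c_i>o(W)$ and $sc_i>o(W')$. The predecessors of $c_i$ and $sc_i$ then lie in $Q$ and $sQ$ respectively, so they correspond under $s$ by \eqref{eq:cells}. Thus $c_i$ satisfies \eqref{eq:good}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:partition}]
Choose $n$ larger than the depth of every gap that contains an endpoint of some $O_s$, and of every cut $c\subset O_s$ that violates \eqref{eq:good} for some $s$. Let $|w|\ge n$, and suppose that $I_w$ meets $O_s$. Then $I_w\subset O_s$.

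Write $s(c_w)=c_{w'}$. By \eqref{eq:good} we have $s(I_w)=I_{w'}$, hence $s(I_{wi})=I_{w'i}$ for $i=0,1$. Applying \eqref{eq:good} to $c_{wi}$ gives $I(sc_{wi})=I_{w'i}$. Distinct indices give distinct intervals, so $s(c_{wi})=c_{w'i}$. By induction, $s$ is a prefix replacement on $I_w$. The partition is therefore invariant.

By (V1) the function $N$ is integrable, so almost every point of $H$ lies in a cut. There are countably many cuts by Lemma \ref{l:all}, and each contains at most two points of $\Lambda$. Hence $\Lambda$ has zero measure.
\end{proof}

\section{Realization}\label{s:real}

Fix an invariant binary partition of $\Lambda$, and an integer $n$ as in Definition \ref{d:binary} which exceeds the depth of every gap of $\cJ_0$.

\subsection{Dyadic coordinates}
A \emph{standard dyadic interval} is an interval $[p/2^k,(p+1)/2^k]$. Thompson's group $T$ consists of the homeomorphisms of $\R/\Z$ which map each interval of some finite subdivision into standard dyadic intervals affinely onto a standard dyadic interval, preserving orientation.

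We attach a standard dyadic interval $\Delta_w$ to each $w$, in two ways. In both, $\Delta_{w0}$ is the left half of $\Delta_w$.
\begin{enumerate}[(a)]
\item $\Delta_\varnothing=[0,1]$, and $\Delta_{w1}$ is the right half of $\Delta_w$.
\item $\Delta_\varnothing=[0,1/2]$, and $\Delta_{w1}$ is the right half of $\Delta_w$ if $c_w$ is a point, and its rightmost quarter if $c_w$ is a gap.
\end{enumerate}
Send $c_w$ affinely onto $[\max\Delta_{w0},\min\Delta_{w1}]$, which is a point or a standard dyadic interval. This defines a non-decreasing map on a dense subset of $H$, with dense image in $\Delta_\varnothing$. It extends to a continuous non-decreasing map on $\overline H$ which sends each $\overline{I_w}$ onto $\Delta_w$.

In case (a) we call this map $h_0$. It separates distinct cuts, so its non-trivial fibres are exactly the gaps. In case (b) we call it $h$. It is a homeomorphism, and it sends every gap onto a standard dyadic interval.

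\begin{lem}\label{l:affine}
Let $g$ be a prefix replacement from $I_w$ to $I_{w'}$, and let $A:\Delta_w\to\Delta_{w'}$ be the increasing affine bijection. Then $h_0g=Ah_0$ on $\overline{I_w}$ in case \textup{(a)}, and $hg=Ah$ on $\Lambda\cap\overline{I_w}$ in case \textup{(b)}.
\end{lem}

\begin{proof}
The cut $c_{wu}$ is a gap if and only if $c_{w'u}$ is. By induction, $A(\Delta_{wu})=\Delta_{w'u}$ for all $u$. So the first identity holds on the cuts $c_{wu}$, and the second holds at their endpoints. Both extend by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:group}]
Use the system of Example \ref{e:group}. Extend $h$ to the circle by sending the arc complementary to $H$ onto $[1/2,1]$. From now on we count this arc as a gap. For $g\in G$, let $\rho(g)$ be the homeomorphism which equals $hgh^{-1}$ on $h(\Lambda)$ and is affine on each gap of $h(\Lambda)$. This defines a homomorphism.

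Let $g$ be a generator. For $|w|=n$, one of the branches of $g$ is a prefix replacement on $I_w$. By Lemma \ref{l:affine}, $\rho(g)$ maps $\Delta_w$ affinely onto a standard dyadic interval. The rest of the circle consists of finitely many gaps of $h(\Lambda)$. These, and their images, are standard dyadic intervals. So $\rho(g)\in T$, and hence $\rho(G)\subset T$.

The map $h_0$ induces a monotone degree-one map of the circle which collapses exactly the gaps. The intervals $\Delta_w$ of case (a) with $|w|=n$ cover the circle. By Lemma \ref{l:affine}, every generator acts on the quotient as an element of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fol}]
Use the system of Example \ref{e:fol}, and let $\mu$ be the probability measure with distribution function $h_0$. It has no atoms and its support is $\Lambda$. The intervals $I_w$ with $|w|=n$ cover all but finitely many points of $\Lambda$. By Lemma \ref{l:affine}, a generator $s$ multiplies $\mu$ by a power of $2$ on each of them that meets $O_s$. So the conclusion holds for generators, and hence for words. Near each point of $\Lambda$, a holonomy map coincides with a word.
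\end{proof}

\subsection{Finiteness}

\begin{lem}\label{l:types}
For every $w$, some word is a prefix replacement from $I_w$ to an interval of depth less than $n$.
\end{lem}

\begin{proof}
By Proposition \ref{p:gap}, $I_w$ contains a gap $J\in\cJ$. Follow a word that maps $J$ to a gap of $\cJ_0$. As long as the current image of $I_w$ has depth at least $n$, the next letter $s$ is a prefix replacement on it, since the current image of $J$ lies in $O_s$. An interval of depth at least $n$ contains no gap of $\cJ_0$. So the depth falls below $n$ at the latest at the end of the word.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
The statements on Lebesgue measure follow from Theorem \ref{t:partition}, together with Fubini's theorem in the case of foliations.

By Lemma \ref{l:types}, every cut is in the orbit of one of the $2^n-1$ cuts of depth less than $n$. So there are finitely many orbits of gaps. A semi-exceptional leaf passes through an endpoint of a gap or of $H$, so there are finitely many such leaves. Each component of $M\setminus\cM$ is bordered by one of them, and a leaf borders at most two components. This proves (2).

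For (3), let $x$ be an endpoint of a gap or of $H$. It is an endpoint of some $I_w$, say the left one; the other case is the same with $0$ and $1$ exchanged. In the coordinate $h$, a word that fixes $x$ acts on $\Lambda$ near $x$ as a homothety with ratio in $2^\Z$. So the group of restricted germs embeds in $\Z$.

It remains to see that this group is not trivial. By Lemma \ref{l:types}, there are $k<l$ such that $I_{w0^k}$ and $I_{w0^l}$ are sent to the same interval by prefix replacements. This gives a prefix replacement from $I_{w0^k}$ to $I_{w0^l}$. It fixes $x$, and its ratio is $2^{k-l}\ne1$.
\end{proof}

\section{Ergodicity}\label{s:erg}

We use three classical results on transversely oriented, codimension-one $C^2$ foliations of closed manifolds and on circle diffeomorphisms.
\begin{enumerate}[(i)]
\item If there is no invariant transverse measure, then some holonomy map has a hyperbolic fixed point. This is the general form of Sacksteder's theorem; see \cite{DKN07} and \cite[\S3.2]{NavBook}.
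\item If all leaves are dense and have trivial holonomy, then the holonomy pseudogroup is equivalent to that of a finitely generated abelian group of $C^2$ diffeomorphisms acting freely on the circle; see \cite{Sac} and \cite[Chapter 9]{CaCo}.
\item A $C^2$ circle diffeomorphism without periodic points is ergodic for Lebesgue measure. This is due to Herman and Katok \cite[Theorem 12.7.2]{KH}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:ergodic}]
The statement for groups follows from the one for foliations by suspension.

Suppose first that there is an invariant transverse measure. By minimality it has full support and no atoms, so all leaves have trivial holonomy. The group in (ii) is infinite, so it has an element of infinite order. This element has no periodic point, and (iii) concludes.

Otherwise, by (i), there is a leaf $L$ with hyperbolic holonomy. In Example \ref{e:fol}, take for $K$ a compact interval, and take the endpoints of the domains in $L$. Let $F\subset L$ consist of these endpoints and one point of $L\cap K$. Since $L$ is dense, Proposition \ref{p:basic} applies to every open interval contained in $K$.

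Suppose that some measurable union of leaves and its complement both have positive measure. Let $Y$ and $Z$ be their traces on $X$. By minimality, both have positive measure in every interval of $X$.

Each $p\in F$ is fixed by a hyperbolic contraction $f$ that preserves $Z$. Let $D$ be a fundamental domain for $f$ on either side of $p$. The iterates of $f$ have uniformly bounded distortion on $D$, so $Z$ occupies a definite proportion of each $f^k(D)$. The lengths of these intervals for the measure $dx/|x-p|$ are bounded above and below. Hence there is $\tau>0$ such that
\begin{equation}\label{eq:tau}
\int_{e^{-\tau}r}^{r}\mathbf 1_Z(p\pm t)\,\frac{dt}t\ge2\kappa+2\quad\text{for all }p\in F,\ 0<r\le\diam X,
\end{equation}
and for both signs.

Put $\eta=e^{-\tau-\kappa}/4$. By the Lebesgue density theorem, there are $r_0>0$ and infinitely many points $x\in Y\cap K$ with the following property: $Z$ occupies a proportion less than $\eta$ of every interval of length less than $r_0$ that has $x$ as an endpoint. Choose two such points $a<b$ with $b-a<r_0$. Let $y$ and $g$ be given by Proposition \ref{p:basic} for $(a,b)$. By symmetry we may assume that $b-y\le y-a$.

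Write $a'=g(a)$, $p=g(y)$, $b'=g(b)$ and $r=\min\{p-a',\,b'-p\}$. For a Borel set $B\subset(p,b')$,
\[\lambda\big((a',p)\times B\big)=\int_{B-p}\frac{p-a'}{t\,(t+p-a')}\,dt.\]
For $t\le r$ the integrand lies between $1/(2t)$ and $1/t$. Its integral over $r<t<b'-p$ is at most $\log2$. Taking $B=(p+e^{-\tau}r,\,b')$ and using \eqref{eq:tau}, we get
\[\lambda\big((a',p)\times B\big)\le\tau+\log2,\qquad\lambda\big((a',p)\times(B\cap Z)\big)\ge\kappa+1.\]

Let $g^{-1}(B)=(z,b)$. By Proposition \ref{p:basic}, the first inequality gives
\[\frac{(b-y)(z-a)}{(z-y)(b-a)}=e^{\lambda((a,y)\times(z,b))}\le2e^{\tau+\kappa}.\]
As $z-a\ge(b-a)/2$, it follows that $z-y\ge\eta(b-y)$. The second inequality gives
\[1\le\lambda\big((a,y)\times((z,b)\cap Z)\big)\le\frac{|(y,b)\cap Z|}{z-y}.\]
Therefore $|(y,b)\cap Z|\ge\eta(b-y)$, which contradicts the choice of $b$.
\end{proof}

\end{document}
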